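\documentclass[10pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\bR{\mathbf{R}}
\def\bP{\mathbf{P}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cN{\mathcal{N}}
\def\cP{\mathcal{P}}
\def\cR{\mathcal{R}}
\def\sgn{\mathop{\rm sgn}}

\begin{document}

\title{Explosive Resonances and Nonlinear Instability\\ of Tops Filled with an Ideal Liquid}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The steady spin of a symmetric top, free or heavy, is considered when a spheroidal cavity in the top is filled with an ideal incompressible liquid. The classical energy criterion for stability leaves out a large region where the spin is linearly stable; Kelvin's long liquid gyrostat is the best known example. We prove that the spin is nonlinearly unstable for a dense set of parameters in this region. Hence the interior of the set of stable parameters is exactly the set given by the energy criterion. The instability is caused by a resonance of the nutation, whose energy is negative, with two inertial waves. We construct smooth solutions of the full 3D Euler equations, coupled to the top, which converge to the steady spin like $1/|t|$ in every $C^k$ norm as $t\to-\infty$. Arbitrarily small smooth perturbations therefore tilt the axis by a fixed angle, in the absence of any dissipation.
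\end{abstract}

%-------------------------------------------------
\section{Introduction}
%-------------------------------------------------

Whether a spinning body filled with an ideal liquid keeps its axis is one of the oldest questions of hydrodynamic stability. Kelvin \cite{Kel} observed that a thin spheroidal shell full of water spins steadily if it is slightly oblate, and tumbles if it is slightly prolate. According to the linear theory of Greenhill \cite{Gre}, stability returns when the shell is more than three times as long as it is wide. That theory was developed by Zhukovsky, Hough and Poincar\'e \cite{Poi}, and was extended to the heavy top by Sobolev \cite{Sob}; see the monograph \cite{Mo-Ru}. Nonlinear stability is known when the spin minimizes the energy at fixed angular momentum. For the other linearly stable tops with a nonspherical cavity, the long gyrostat among them, the nonlinear problem has to our knowledge remained open.

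We use axes attached to the body and centered in the cavity
\[ D=\{x\in\bR^3:\ x_1^2+x_2^2+x_3^2/c^2<1\},\qquad c>0 . \]
The liquid has density one, and the body turns about a point of its axis of symmetry $e_3$. Let $v$ be the velocity of the liquid relative to the body, $\omega$ the angular velocity of the body, and $\gamma$ the upward unit vector. The equations of motion are \cite{Mo-Ru}:
\begin{subequations}\label{top}
\begin{gather}
\partial_tv+v\cdot\nabla v+\dot\omega\times x+2\omega\times v=-\nabla p,\quad \nabla\cdot v=0,\quad v\mbox{ tangent to }\partial D,\label{top_a}\\
\dot K+\omega\times K=g\,\gamma\times e_3,\qquad K=\mathbf{I}\omega+\int_Dx\times v\,dx,\label{top_b}\\
\dot\gamma+\omega\times\gamma=0 .\label{top_c}
\end{gather}
\end{subequations}
Here $\mathbf{I}={\rm diag}(A,A,C)$ is the inertia tensor of the top with the liquid frozen. The unit of time is chosen so that the \textit{steady spin} is
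\begin{equation}\label{spin}
v=0,\qquad\omega=\gamma=e_3 .
\end{equation}
Thus $g=\beta/\Omega^2$, where $\Omega$ is the physical rate of spin and $\beta$ is the weight times the height of the center of mass above the pivot. The free gyrostat corresponds to $g=0$. With $I_0=\int_Dx_1^2\,dx$, any shell of positive mass satisfies
\begin{equation}\label{adm}
C>2I_0,\qquad 2A-C>2c^2I_0,
\end{equation}
and we always assume this. In particular $\mathbf{I}$ exceeds the inertia tensor $I_0\,{\rm diag}(1+c^2,1+c^2,2)$ of the liquid, so that the form
\[ T(v,\omega)=\int_D|v|^2dx+2\omega\cdot\int_Dx\times v\,dx+\omega\cdot\mathbf{I}\omega \]
is positive definite.

Eqs. (\ref{top}) conserve the energy $\frac12T+g\gamma_3$, the vertical angular momentum $\gamma\cdot K$, and $|\gamma|^2$. Write $U=(v,\omega-e_3,\gamma-e_3)$, $\gamma_\perp=\gamma_1+i\gamma_2$ and $\omega_\perp=\omega_1+i\omega_2$. Up to a constant, the integral $T+2g\gamma_3-2\gamma\cdot K+(C-g)|\gamma|^2$ is the quadratic form
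\begin{equation}\label{energy}
\cE(U,U)=T(v,\omega-\gamma)+(C-A-g)|\gamma_\perp|^2-g(\gamma_3-1)^2 .
\end{equation}
On the sphere $|\gamma|=1$ the last term is of fourth order near $e_3$. This gives Rumyantsev's criterion \cite{Mo-Ru}: if
\begin{equation}\label{rum}
g<C-A,
\end{equation}
the steady spin is \textit{stable}, in the sense that smooth solutions which start close to it in $L^2$ stay close in $L^2$ as long as they exist.

For a viscous liquid, (\ref{rum}) is the true threshold, since dissipation amplifies disturbances with $\cE<0$; see \cite{D-G-M-Z} for the free body and \cite{K-S-Y}, \cite{Ga-Ma} for the heavy top. For an ideal liquid in a cylinder, Stewartson \cite{Ste} found linear instabilities due to resonances between the nutation and single inertial waves. Neither mechanism is present in (\ref{top}). In a spheroid only the flows of uniform vorticity are linearly coupled to the body, and linear stability is decided by a cubic equation, whose roots are real and simple on a large open part of the region $g>C-A$.

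In this article we prove that (\ref{rum}) is nevertheless sharp. \textit{For every transcendental $c$, and for all $A$ and $C$, the steady spin is nonlinearly unstable for a dense set of values $g>C-A$. The same holds for a dense set of $A>C-g$ when $C$ and $g$ are fixed, in particular for the free gyrostat} (Theorem \ref{main} and Corollary \ref{sharp}). The perturbations are small in every $C^k$ norm, and the instability is seen on the axis of the top. No truncation of the Euler equations is made.

The instability comes from a triad made of the nutation, of frequency $\nu$, and of two inertial waves of frequencies $\lambda_1,\lambda_2>0$ with $\lambda_1+\lambda_2=\nu$. The amplitudes obey
\begin{equation}\label{triad}
\dot a_1=\lambda_1\Gamma\,a_3\bar a_2,\qquad
\dot a_2=\lambda_2\Gamma\,a_3\bar a_1,\qquad
\dot a_3=\nu\,\Gamma\,a_1a_2,\qquad\Gamma>0 .
\end{equation}
Triads of inertial waves, singled out by adjusting the proportions of a fixed container, are studied by Golse, Mahalov and Nicolaenko \cite{G-M-N}. They obey rigid body equations and stay on a sphere of constant energy. System (\ref{triad}) conserves instead the indefinite form $|a_1|^2+|a_2|^2-|a_3|^2$, and its three amplitudes can grow together like $1/|t|$. Such ``explosive'' resonances go back to Cherry \cite{Che}, and are known at the level of amplitude equations for shear flows \cite{Cr-Ad}. The coupling of two inertial waves by the strain of a precessing flow was found by Kerswell \cite{Ker}, for a spheroid whose motion is prescribed.

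Three difficulties separate (\ref{triad}) from a theorem on (\ref{top}). First, the coupling $\Gamma$ must be nonzero for a dense set of frequencies; we show this with wave packets. Second, the inertial frequencies are dense in $[-2,2]$, and the triad could excite an infinite chain of further resonances. We exclude this by computing the degree of each frequency as an algebraic function of $c$. Third, the solution must be controlled on an infinite time interval, whereas the Coriolis operator of a bounded domain is not skew-symmetric in the usual Sobolev spaces. We prove energy estimates in norms defined by orthogonal polynomials. The solution is then obtained from a formal series in $1/|t|$ and $\log|t|$, as in the theory of Kozlov and Furta \cite{Ko-Fu} for ordinary differential equations. The use of approximate solutions of high order to absorb the growth in an energy estimate is familiar from \cite{Grn}.

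%-------------------------------------------------
\section{Inertial waves and nutations of the liquid-filled top}
%-------------------------------------------------

Let $H$ be the subspace of $L^2(D)^3$ of solenoidal fields tangent to $\partial D$, and $\bP$ the orthogonal projection onto $H$. We write $\|\cdot\|$ for the $L^2$ norm. Spaces and multilinear maps are complexified when needed; the dot product is always bilinear. Let $\cP_n$ be the space of polynomial vector fields of degree at most $n$. The following structure is known.

\begin{prop}\label{poly} {\em (\cite{Ba-Ri}, \cite{CdV-Vi})}
The projection $\bP$ maps $\cP_n$ into itself. The space $H$ is the orthogonal sum of the spaces $V_n=H\cap\cP_n\cap\cP_{n-1}^\perp$, $n\geq1$, and $\dim V_n=n(n+2)$. For every constant matrix $M$, one has $MV_n\perp V_{n'}$ if $n\neq n'$.
\end{prop}

\textit{Proof.} Let $S_n$ be the space of scalar polynomials of degree at most $n$. For $f\in\cP_n$, the equation $\nabla\cdot f=0$ amounts to $\dim S_{n-1}$ linear conditions. Tangency means that $f\cdot(x_1,x_2,x_3/c^2)$ vanishes on $\partial D$, which amounts to $\dim S_{n+1}-\dim S_{n-1}$ conditions. The divergence theorem gives one relation between them. So $H\cap\cP_n$ has codimension at most $\dim\nabla S_{n+1}$ in $\cP_n$. As it is orthogonal to gradients, $\cP_n=(H\cap\cP_n)\oplus\nabla S_{n+1}$. Therefore $\bP$ preserves $\cP_n$. Being self-adjoint, it also preserves $\cP_n\cap\cP_{n-1}^\perp$, and so does multiplication by $M$. The remaining assertions follow from the density of polynomials and a count of dimensions. $\ \blacksquare$
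\medskip

An \textit{inertial wave} of frequency $\lambda$ is a nonzero solution $\Phi\in H$ of
\begin{equation}\label{wave}
-i\lambda\Phi+2\bP(e_3\times\Phi)=0 .
\end{equation}
Rotations about $e_3$ act on fields, on vectors, and hence on $U$. We say that an object has \textit{azimuthal number} $m$ if the rotation of angle $\alpha$ multiplies it by $e^{-im\alpha}$.

Given $n\geq1$ and $|m|\leq n$, put $\ell=n+1$ and $d=\ell-|m|$. Let $z_1<\dots<z_d$ be the zeros in $(-1,1)$ of the Legendre function $P_\ell^{|m|}$, and set
\begin{equation}\label{disp}
F(\mu)=\frac{|m|}{\mu+\sgn m}+\sum_{j=1}^d\frac{b_j}{\mu-\mu_j},\qquad
b_j=\frac1{z_j^2+c^2(1-z_j^2)},\quad\mu_j=z_j\sqrt{b_j},
\end{equation}
the first term being absent if $m=0$. One has $-1<\mu_1<\dots<\mu_d<1$. All residues are positive, so $F$ has one simple zero between any two consecutive poles, and no other zero. The next lemma is a form of Bryan's dispersion relation.

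\begin{lem}\label{bryan} {\em (\cite{Bry}, \cite{Ba-Ri})}
The space $V_n$ has an orthonormal basis of inertial waves, with exactly one wave of azimuthal number $m$ and frequency $\lambda=2\mu$ for each $|m|\leq n$ and each zero $\mu$ of $F$.
\end{lem}

From now on a ``wave'' is an element of one of these bases, up to a phase. We call it \textit{central} if $d$ is even and $\mu_{d/2}<\mu<\mu_{d/2+1}$. Keeping fixed $n$, $m$ and the rank of the zero, we regard each frequency as a real analytic function $\lambda(c)$ on $(0,\infty)$, with values in $(-2,2)$.

\begin{lem}\label{branches}
\begin{itemize}
\item[(i)] As $c\to0$, each frequency has a limit, which is nonzero if $m\neq0$. A positive frequency of a noncentral wave tends to $2$.
\item[(ii)] For central waves, $|\lambda|\leq2\ell^{-1/2}/\min(1,c)$.
\item[(iii)] If $m\neq0$, the function $\lambda$ is algebraic of degree exactly $d$ over the field $\bR(c^2)$.
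\item[(iv)] A linear relation with integer coefficients between frequencies which holds at one transcendental value of $c$ holds for all $c$.
\end{itemize}
\end{lem}

Both lemmas are proven in the Appendix.

We return to the top. Since $\bP(\omega\times x)\in V_1$, the spaces $V_n$ with $n\geq2$ do not contribute to $K$. We split the phase space as
\[ \cB\oplus V_2\oplus V_3\oplus\cdots,\qquad\cB=V_1\times\bR^3\times\bR^3 , \]
and call $U$ \textit{polynomial} if it has finitely many components. The subspace $\cB$ is invariant under (\ref{top}); it consists of the classical motions of uniform vorticity. After (\ref{top_a}) is projected by $\bP$, the operator acting on $(\partial_tv,\dot\omega)$ in (\ref{top_a})--(\ref{top_b}) is that of the form $T$. It is the identity on $V_n$, $n\geq2$, and is invertible on $V_1\times\bR^3$. Hence (\ref{top}), with $\gamma\in\bR^3$, is equivalent to
\begin{equation}\label{LQ}
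\dot U=LU+Q(U,U),
\end{equation}
where $L$ is linear and $Q$ bilinear. Both commute with rotations about $e_3$ and preserve polynomials. The operator $L$ preserves $\cB$, and equals $-2\bP(e_3\times\cdot)$ on $V_n$, $n\geq2$. We order the arguments of $Q$ so that, for $U=(v,\eta,\cdot)$ and $W=(v',\cdot,\cdot)$, the components of $Q(U,W)$ in $V_n$, $n\geq2$, are those of
\begin{equation}\label{Qform}
-\bP(v\cdot\nabla v'+2\eta\times v').
\end{equation}
The conservation of (\ref{energy}) is expressed by the identities
\begin{equation}\label{cons}
\cE(LU,U)=0,\qquad\cE(Q(U,U),U)=0 .
\end{equation}
An eigenvector of $L$ with eigenvalue $-i\nu$ is said to have frequency $\nu$. The frequencies on $\cB$ are governed by the function
\begin{equation}\label{G}
G(\nu)=(1-\nu)C-(1-\nu)^2\Big(A+\frac{\kappa\nu}{\nu_0-\nu}\Big),\qquad
\nu_0=\frac2{1+c^2},\quad\kappa=\frac{4c^2I_0}{1+c^2}.
\end{equation}

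\begin{lem}\label{nut}
Let $c\neq1$. The equation $G(\nu)=g$ has three roots, counted with multiplicity, and each is a frequency of $L$ on $\cB$, with azimuthal number $-1$.
\begin{itemize}
\item[(i)] If $g>C-A$ and the roots are real and simple, one of them satisfies
\begin{equation}\label{neg}
0<\nu<1,\qquad G'(\nu)>0 .
\end{equation}
\item[(ii)] If a root satisfies (\ref{neg}), the three roots are real and simple, and $L$ is diagonalizable on $\cB$ with real frequencies. The eigenvector $\Phi_3$ of frequency $\nu$ and azimuthal number $-1$ has negative energy: $\cE(\Phi_3,\bar\Phi_3)<0$.
\end{itemize}
\end{lem}

\textit{Proof.} The part of $\cB$ of azimuthal number $0$ consists of the fields $v$ proportional to $e_3\times x$ and the vectors proportional to $e_3$, and $L$ vanishes on it. In the remaining part,
\[ v=\big(w_2x_3/c,\,-w_1x_3/c,\,c(w_1x_2-w_2x_1)\big). \]
With $w=w_1+iw_2$, the curl of (\ref{top_a}) and Eqs. (\ref{top_b})--(\ref{top_c}) linearize to
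\begin{gather*}
(1+c^2)\dot w+2c\,\dot\omega_\perp=-2iw,\qquad\dot\gamma_\perp+i\gamma_\perp=i\omega_\perp,\\
\dot K_\perp+iK_\perp-iC\omega_\perp=-ig\gamma_\perp,\qquad K_\perp=A\omega_\perp+2cI_0w .
\end{gather*}
If $G(\nu)=g$, these have the solution $e^{-i\nu t}(w,\omega_\perp,\gamma_\perp)$ with
\begin{equation}\label{evec}
\gamma_\perp=1,\qquad\omega_\perp=1-\nu,\qquad w=\frac{2c\nu q}{1+c^2},\qquad q=\frac{1-\nu}{\nu_0-\nu}.
\end{equation}
For real $\nu$ this is the real part of $e^{-i\nu t}\Phi_3$, where
\begin{equation}\label{Phi3}
\Phi_3=(Mx,(1-\nu)e,e),\qquad e=(1,-i,0),\qquad M=iw\,(c\,e_3\otimes e-c^{-1}e\otimes e_3).
\end{equation}

By (\ref{adm}), $A>\kappa$. Since $\nu_0\neq1$, the function $(\nu-\nu_0)(G-g)$ is a cubic which does not vanish at $\nu_0$. Moreover $G\to-\infty$ as $\nu\to\pm\infty$ and as $\nu\uparrow\nu_0$, while $G\to+\infty$ as $\nu\downarrow\nu_0$. It follows that there are three simple real roots if and only if $G'>0$ at some real root. Next,
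\[ G'(\nu)=-C+2(A-\kappa)(1-\nu)+\kappa\nu_0\Big(1-\frac{(1-\nu_0)^2}{(\nu-\nu_0)^2}\Big). \]
This is negative for $\nu\geq1$, because $\kappa\nu_0\leq2I_0<C$. For $\nu\leq0$ it is at least $G'(0)=2A-C-2c^2I_0>0$, so that $G(\nu)\leq G(0)=C-A$. This proves (i).

In case (ii), the three eigenvectors (\ref{Phi3}), their conjugates and the part of azimuthal number $0$ span $\cB$. Finally, (\ref{energy}), (\ref{evec}) and $g=G(\nu)$ give
\begin{align*}
\tfrac12\cE(\Phi_3,\bar\Phi_3)&=A\nu^2-4cI_0\nu w+I_0(1+c^2)w^2+C-A-g\\
&=\nu\big(C-2A(1-\nu)+\kappa(1-3\nu)q+\kappa\nu q^2\big)=-\nu G'(\nu).\qquad\blacksquare
\end{align*}

We call $\Phi_3$ the \textit{nutation}. Under (\ref{neg}) the group $e^{tL}$ is bounded in $L^2$, that is, the steady spin is linearly stable.

\begin{defn}\label{unst}
The steady spin is unstable if (\ref{top}) has a smooth solution on some interval $(-\infty,t_0]$, with $|\gamma|=1$, such that $\gamma_\perp(t_0)\neq0$, $\omega_\perp(t_0)\neq0$, and $U(t)\to0$ in $C^k(\overline D)$ for every $k$ as $t\to-\infty$.
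\end{defn}

This implies Lyapunov instability: the data $U(t)$ are arbitrarily small for $t$ near $-\infty$, and all of them lead to the same tilted state $U(t_0)$. Our main result is the following.

\begin{thm}\label{main}
Let $c>0$ be transcendental. There is a countable dense set $\cN_c\subset(0,1)$, depending only on $c$, with the following property. If
\[ \nu\in\cN_c,\qquad G(\nu)=g,\qquad G'(\nu)>0, \]
then the steady spin is linearly stable, and yet unstable. More precisely, (\ref{top}) has a smooth solution on an interval $(-\infty,t_0]$, with $|\gamma|=1$, such that $\|U(t)\|_{C^k}=O(1/|t|)$ for every $k$, and for some $a\neq0$,
\begin{equation}\label{asym}
(\gamma_\perp,\omega_\perp)=\frac{a\,e^{-i\nu t}}{|t|}\,(1,1-\nu)+O(|t|^{-3/2})\qquad(t\to-\infty).
\end{equation}
\end{thm}

\begin{cor}\label{sharp}
Let $c$ be transcendental. For fixed $A,C$, the unstable values of $g$ are dense in $(C-A,\infty)$. For fixed $C,g$, the unstable values of $A$ are dense among those satisfying (\ref{adm}) and $A>C-g$. Consequently the interior of the set of stable parameters $(c,A,C,g)$ is $\{g<C-A\}$. For the free gyrostat, the interior of the set of stable parameters $(c,A,C)$ is $\{A<C\}$.
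\end{cor}

\textit{Proof.} On each of these half-lines the roots of $G=g$ are simple except at finitely many points. Indeed, $\nu=1$ is never a multiple root, as $G'(1)=-C$, and at any other multiple root the varying parameter is a critical value of a fixed nonconstant rational function. If a root is not real, the ordinary differential equation on $\cB$ has an unstable manifold. Its orbits satisfy Definition \ref{unst}, by (\ref{evec}) and the conservation of $|\gamma|$. Otherwise Lemma \ref{nut} gives a root satisfying (\ref{neg}). Since $\partial\nu/\partial g=1/G'(\nu)$ and $\partial\nu/\partial A=(1-\nu)^2/G'(\nu)$ do not vanish, an arbitrarily small change of the parameter brings $\nu$ into $\cN_c$. The last two assertions follow from (\ref{rum}) and the density of transcendental numbers. $\ \blacksquare$
\medskip

The resonant parameters also rule out quantitative stability estimates on a residual set.

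\begin{cor}\label{resid}
Fix $A$, $C$, a transcendental $c$, and a positive function $\phi$ with $\phi(\epsilon)\to0$ as $\epsilon\to0$. For all $g$ in a dense $G_\delta$ subset of $(C-A,\infty)$ and every $k\geq1$, there is a smooth solution with $\epsilon=\|U(0)\|_{C^k}<1/k$ and $|\gamma_\perp(t)|>\phi(\epsilon)$ at some $t>0$.
\end{cor}

\begin{rem}
For a free shell whose mass tends to zero, $A\to I_0(1+c^2)$, $C\to2I_0$, and the cubic becomes
\[ (\nu-1)\Big(\nu^2-\nu+\frac2{c^2-1}\Big)=0 . \]
This is Greenhill's condition: the roots are real and simple for $c<1$ and for $c>3$. Thus, for every transcendental $c>3$, there are shells with arbitrarily small moments of inertia for which Kelvin's gyrostat is linearly stable and nonlinearly unstable. For an upright heavy top with $A\geq C$ and transcendental $c$, the unstable rates of spin $\Omega$ are dense in $(0,\infty)$. In contrast with Lagrange's top, no rate of spin is large enough to guarantee stability.
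\end{rem}

\begin{rem}
Some restriction on $c$ is necessary. For $c=1$ the liquid exerts no torque about the center of the cavity, and a rapidly spinning top is stable whatever the sign of $C-A$. We do not decide Lyapunov stability for the remaining individual parameters; these include the other algebraic values of $c$ and the exactly massless shell. The angle $|\gamma_\perp(t_0)|$ reached in Theorem \ref{main} depends on the resonance.
\end{rem}

Theorem \ref{main} and Corollary \ref{resid} are proven in Section 4.

%-------------------------------------------------
\section{Resonant triads: the explosive case}
%-------------------------------------------------

Fix a transcendental $c$. By (\ref{Phi3}), the strain of the nutation is
\begin{equation}\label{strain}
M+M^T=iw(c-c^{-1})\Sigma,\qquad\Sigma=e_3\otimes e+e\otimes e_3,
\end{equation}
and $w\neq0$ for $0<\nu<1$. The matrix $\Sigma$ does not depend on the top.

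\begin{defn}\label{pair}
A coupled pair consists of two noncentral waves $\Phi_1,\Phi_2$, with frequencies $\lambda_1,\lambda_2\in(0,\frac12)$ and nonzero azimuthal numbers $m_1,m_2$, such that
\[ \int_D\bar\Phi_1\cdot\Sigma\bar\Phi_2\,dx\neq0 . \]
The set $\cN_c$ is the set of the sums $\lambda_1+\lambda_2$ over all coupled pairs.
\end{defn}

By Proposition \ref{poly} the two waves lie in the same $V_n$. Rotational symmetry gives $m_1+m_2=-1$. Therefore $m_1$ and $m_2$ are coprime and of opposite signs, and
\begin{equation}\label{ms}
|m_1-m_2|\geq3,\qquad\big||m_1|-|m_2|\big|=1,\qquad n\geq2 .
\end{equation}

\begin{prop}\label{dense}
The set $\cN_c$ is dense in $(0,1)$.
\end{prop}

\textit{Proof.} Let $J$ be an open interval with closure in $(0,\frac12)$. We shall find a coupled pair with both frequencies in $J$. Choose a unit vector $\xi=(\xi_1,0,\xi_3)$ with $2\xi_3\in J$, and put $h=(\xi_3,-i,-\xi_1)$. Then
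\[ \xi\cdot h=0,\qquad-2i\xi_3h+2e_3\times h=2i\xi_1\xi . \]
For a real nonzero $\chi\in C_c^\infty(D)$, let $f_R^\pm=\chi(x)e^{\pm iR\xi\cdot x}h$ and let $R\to\infty$. Up to $O(1/R)$ in $L^2$, the field $f_R^\pm$ is the curl of a compactly supported field, and $\chi e^{\pm iR\xi\cdot x}\xi$ is a gradient. Hence
\[ \|f_R^\pm-\bP f_R^\pm\|\to0,\qquad\|-2i\xi_3f_R^\pm+2\bP(e_3\times f_R^\pm)\|\to0 . \]
Expand $\bP f_R^\pm$ in waves. By the second relation, the part with frequencies outside $J$ tends to zero. The central waves with frequency in $J$ are finite in number, by Lemma \ref{branches}(ii), and their part tends to zero because $f_R^\pm\to0$ weakly. The squared norm of the part with $m=0$ is the average over $\alpha$ of the inner product of $\bP f_R^\pm$ with its rotation of angle $\alpha$. Since $\xi_1\neq0$, it tends to zero by the Riemann--Lebesgue lemma and dominated convergence.

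Thus the distance from $f_R^\pm$ to the span of the noncentral waves with $m\neq0$ and $\lambda\in J$ tends to zero. If no two of these waves formed a coupled pair, $\int\bar f_R^+\cdot\Sigma\bar f_R^-$ would tend to zero. But this integral equals $-2\xi_1(1+\xi_3)\int\chi^2\neq0$. $\ \blacksquare$
\medskip

For the rest of the paper we fix a coupled pair in $V_n$, and a top for which $\nu=\lambda_1+\lambda_2$ satisfies $G(\nu)=g$ and $G'(\nu)>0$. We write $\boldsymbol\lambda=(\lambda_1,\lambda_2)$ and $\mathbf{m}=(m_1,m_2)$. By Lemma \ref{nut} and (\ref{strain}), we may multiply $\Phi_3$, and with it $M$, by a complex number so that
\begin{equation}\label{norm}
\cE(\Phi_3,\bar\Phi_3)=-1,\qquad\Gamma:=-\frac1\nu\int_D\bar\Phi_1\cdot(M+M^T)\bar\Phi_2\,dx>0 .
\end{equation}
The next lemma controls the resonances of all orders that the triad can generate.

\begin{lem}\label{finite}
There are only finitely many pairs $(k,\Phi)$, where $k\in\mathbf{Z}^2\setminus\{0\}$ and $\Phi$ is a wave of frequency $k\cdot\boldsymbol\lambda$ and azimuthal number $k\cdot\mathbf{m}$. For each of them $k_1+k_2=\pm1$.
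\end{lem}

\textit{Proof.} Let $\lambda,m,d$ belong to $\Phi$, and $d_j=n+1-|m_j|$. By Lemma \ref{branches}(iv), $\lambda=k_1\lambda_1+k_2\lambda_2$ for all $c$. Letting $c\to0$ we obtain $\lim\lambda=2(k_1+k_2)$, so $|k_1+k_2|\leq1$. If $m$ were zero, $k$ would be a nonzero integer multiple of $(m_2,-m_1)$, and (\ref{ms}) would give $|k_1+k_2|\geq3$. So $m\neq0$. Then $\lim\lambda\neq0$, and $k_1+k_2=\pm1$.

The functions $\lambda_1$ and $\lambda_2$ are different, because their degrees $d_1$ and $d_2$ are different. Since $|k_1(\lambda_1-\lambda_2)|=|\lambda\mp\lambda_2|\leq4$ for all $c$, there are finitely many possible $k$, hence finitely many $m$. Finally $\lambda$ belongs to the field $\bR(c^2,\lambda_1,\lambda_2)$, so $d\leq d_1d_2$ by Lemma \ref{branches}(iii). This leaves finitely many waves. $\ \blacksquare$

\begin{lem}\label{MR}
For $u\in V_n$, the vector $Q(\Phi_3,u)+Q(u,\Phi_3)$ lies in $V_n$. For $u=\bar\Phi_2$ its component on $\Phi_1$ is $\lambda_1\Gamma$, and for $u=\bar\Phi_1$ its component on $\Phi_2$ is $\lambda_2\Gamma$.
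\end{lem}

\textit{Proof.} Let $v=Mx$ and $\eta$ be the velocity and the angular velocity of $\Phi_3$, and let $Z={\rm curl}\,v+2\eta$, a constant vector. The curl of the linearized Eq. (\ref{top_a}) reads
\begin{equation}\label{vort}
2Me_3+i\nu Z=0 .
\end{equation}
The field $u$ does not enter (\ref{top_b})--(\ref{top_c}). The terms of (\ref{top_a}) which are bilinear in $\Phi_3$ and $u$, tested against a polynomial $\varphi\in H$, give
\[ B(u,\varphi)=\int_D(v\cdot\nabla u+Mu+2\eta\times u)\cdot\varphi=\int_D(v\cdot\nabla u+M^Tu+Z\times u)\cdot\varphi . \]
The operator $v\cdot\nabla$ is antisymmetric and does not raise the degree. By Proposition \ref{poly}, $B(u,\varphi)=0$ for $\varphi\in V_{n'}$, $n'\neq n$, including $n'=1$. This proves the first assertion. The two components in question are $-B(\bar\Phi_2,\bar\Phi_1)$ and $-B(\bar\Phi_1,\bar\Phi_2)$, and their sum is $\nu\Gamma$ by (\ref{norm}). It remains to show that
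\begin{equation}\label{ratio}
\lambda_2B(\bar\Phi_2,\bar\Phi_1)=\lambda_1B(\bar\Phi_1,\bar\Phi_2).
\end{equation}

For a constant vector $y$, put $J_y(u,\varphi)=\int_D\det(y,u,\varphi)$. The bracket $[v,\varphi]=v\cdot\nabla\varphi-M\varphi$ belongs to $H$, and $B(u,\varphi)=-\int u\cdot[v,\varphi]+J_Z(u,\varphi)$. By (\ref{wave}), $i\lambda_j\int\bar\Phi_j\cdot\psi=-2J_{e_3}(\bar\Phi_j,\psi)$ for all $\psi\in H$. Hence
\begin{align*}
i\lambda_2B(\bar\Phi_2,\bar\Phi_1)&=2J_{e_3}(\bar\Phi_2,[v,\bar\Phi_1])+i\lambda_2J_Z(\bar\Phi_2,\bar\Phi_1),\\
i\lambda_1B(\bar\Phi_1,\bar\Phi_2)&=-2J_{e_3}([v,\bar\Phi_2],\bar\Phi_1)-i\lambda_1J_Z(\bar\Phi_2,\bar\Phi_1).
\end{align*}
Since $\int v\cdot\nabla\det(e_3,u,\varphi)=0$ and ${\rm tr}\,M=0$, we have
\[ J_{e_3}([v,u],\varphi)+J_{e_3}(u,[v,\varphi])=J_{Me_3}(u,\varphi). \]
The difference of the two lines is therefore $J_{2Me_3+i\nu Z}(\bar\Phi_2,\bar\Phi_1)$, which vanishes by (\ref{vort}). This is (\ref{ratio}). $\ \blacksquare$
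\medskip

We can now average (\ref{LQ}). Let $\mathcal{T}$ be the space of finite sums
\[ Y(\theta)=\sum_{k\in\mathbf{Z}^2}Y^ke^{-ik\cdot\theta},\qquad Y^{-k}=\overline{Y^k},\qquad\theta\in\mathbf{T}^2, \]
where $Y^k$ is polynomial and has azimuthal number $k\cdot\mathbf{m}$. It is closed under $Q$. The operator $\cD=\boldsymbol\lambda\cdot\partial_\theta-L$ is diagonal when each $Y^k$ is expanded in eigenvectors of $L$. Hence $\mathcal{T}=\ker\cD\oplus{\rm im}\,\cD$, and $\cD$ is invertible on its image. Let $\Pi$ be the projection onto $\ker\cD$. It retains, in each $Y^k$, the eigenvectors of frequency $k\cdot\boldsymbol\lambda$.

\begin{thm}\label{resonant}
Let $\theta_3=\theta_1+\theta_2$, and for $a\in\mathbf{C}^3$ let
\[ Y[a]=\sum_{j=1}^3a_j\Phi_je^{-i\theta_j}+c.c.\ \in\ \ker\cD . \]
Then $\Pi Q(Y[a],Y[a])=Y[\dot a]$, where $\dot a$ is given by (\ref{triad}).
\end{thm}

\textit{Proof.} We examine the harmonics $k$ of $Q(Y[a],Y[a])$, up to sign.

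The harmonics $(1,0)$, $(0,1)$, $(2,1)$, $(1,2)$ are products of $\Phi_3$ with an element of $V_n$, and lie in $V_n$ by Lemma \ref{MR}. The last two are removed by $\Pi$, by Lemma \ref{finite}. In $V_n$ a wave is determined by its frequency and its azimuthal number, so the first two give $\lambda_1\Gamma a_3\bar a_2\Phi_1$ and $\lambda_2\Gamma a_3\bar a_1\Phi_2$.

The harmonics $(2,0)$, $(0,2)$, $(2,2)$, $(1,-1)$, $(1,1)$ contain no resonant wave, again by Lemma \ref{finite}. The first four have $|k\cdot\mathbf{m}|\geq2$, and thus no component in $\cB$. The last has azimuthal number $-1$, and gives $\Gamma'a_1a_2\Phi_3$ for some constant $\Gamma'$.

The harmonic $k=0$ is $\sum|a_j|^2X_j$, with $X_j=Q(\Phi_j,\bar\Phi_j)+Q(\bar\Phi_j,\Phi_j)$. We show that $\Pi X_j=0$; for waves in a fixed container this is Greenspan's theorem \cite{Gsp}. Let $\rho={\rm diag}(1,-1,1)$. The involution
\[ \cR:\ (v(x),\omega,\gamma)\longmapsto(-\rho v(\rho x),\rho\omega,\rho\gamma) \]
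reverses time in (\ref{top}) and fixes (\ref{spin}). Thus $\cR L=-L\cR$ and $\cR Q(U,U)=-Q(\cR U,\cR U)$. It preserves $\cB$ and $V_n$, and changes the signs of frequencies and azimuthal numbers. So $\cR\Phi_j$ is $\bar\Phi_j$ times a number of modulus one, and $\cR X_j=-X_j$. It follows that $\cR\Pi X_j=-\Pi X_j$. On the other hand, $\cR$ fixes every element of $\ker L$ of azimuthal number $0$. In $\cB$ this is clear. For an axisymmetric $u\in H$ with $2e_3\times u=-\nabla p$, the pressure depends only on the distance $r$ to the axis. The horizontal part of $u$ is then $f(r)\,e_3\times x$, and $u_3=0$ by incompressibility and tangency. Such a field is fixed by $\cR$. Hence $\Pi X_j=0$.

It remains to find $\Gamma'$. By the first identity (\ref{cons}), ${\rm im}\,\cD$ and $\ker\cD$ are orthogonal for the average of $\cE$ over $\theta$. Averaging the second identity with $U=Y[a]$ and using (\ref{norm}), we get
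\[ {\rm Re}\,\big((\lambda_1+\lambda_2)\Gamma a_3\bar a_1\bar a_2-\Gamma'a_1a_2\bar a_3\big)=0\qquad\mbox{for all }a . \]
Thus $\Gamma'=\nu\Gamma$. $\ \blacksquare$
\medskip

For $t<0$, system (\ref{triad}) has the solution $a^*/|t|$, where
\[ a^*=\frac1\Gamma\Big(\frac1{\sqrt{\lambda_2\nu}},\frac1{\sqrt{\lambda_1\nu}},\frac1{\sqrt{\lambda_1\lambda_2}}\Big). \]
Equivalently, $Y_1=Y[a^*]$ satisfies
\begin{equation}\label{ray}
\cD Y_1=0,\qquad\Pi Q(Y_1,Y_1)=Y_1 .
\end{equation}

%-------------------------------------------------
\section{Exact solutions asymptotic to the explosive orbit}
%-------------------------------------------------

\subsection{Formal solutions to all orders}

Put $\tau=-t$ and $\sigma=\log\tau$. We look for a formal solution of (\ref{LQ}) of the form
\begin{equation}\label{series}
\sum_{j\geq1}\tau^{-j}\,Y_j(\sigma,\theta)\big|_{\theta=\boldsymbol\lambda t},
\end{equation}
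where each $Y_j$ is a polynomial in $\sigma$ with coefficients in $\mathcal{T}$. The terms of order $\tau^{-j-1}$ cancel if
\begin{equation}\label{rec}
\cD Y_{j+1}+(j-\partial_\sigma)Y_j=\sum_{l=1}^{j}Q(Y_l,Y_{j+1-l}),\qquad j\geq1 .
\end{equation}

\begin{prop}\label{formal}
Eqs. (\ref{rec}) have a solution whose first term is the $Y_1$ of (\ref{ray}).
\end{prop}

\textit{Proof.} Write $\ker\cD=\mathcal{K}_0\oplus\mathcal{K}_1$, where $\mathcal{K}_0$ is the harmonic $k=0$ and $\mathcal{K}_1$ the sum of the others. The space $\mathcal{K}_1$ is finite dimensional. For its wave components this is Lemma \ref{finite}. For its components in $\cB$, it suffices to note that $k\mapsto(k\cdot\boldsymbol\lambda,k\cdot\mathbf{m})$ is injective, because $\lambda_1,\lambda_2>0$ and $m_1m_2<0$. Since $Y_1$ has no harmonic $k=0$, the operator
\[ \mathcal{M}X=\Pi\big(Q(Y_1,X)+Q(X,Y_1)\big),\qquad X\in\ker\cD, \]
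maps $\mathcal{K}_0$ into $\mathcal{K}_1$. Therefore $\mathcal{M}$ has finite rank.

For $j=1$, the projection of (\ref{rec}) by $\Pi$ is (\ref{ray}), and the projection by $1-\Pi$ determines $(1-\Pi)Y_2$. Let $j\geq2$, and suppose that $Y_1,\dots,Y_{j-1}$ and $(1-\Pi)Y_j$ are known. The projection of (\ref{rec}) by $\Pi$ is
\[ (j-\mathcal{M}-\partial_\sigma)\,\Pi Y_j=F_j, \]
with a known polynomial $F_j(\sigma)$. The range of $\mathcal{M}$ and the coefficients of $F_j$ span a finite dimensional space invariant under $\mathcal{M}$. In this space we have a linear differential system with constant coefficients and polynomial right hand side, and such a system has a polynomial solution. The projection by $1-\Pi$ then determines $(1-\Pi)Y_{j+1}$. $\ \blacksquare$

\subsection{Energy estimates on an infinite time interval}

For $u\in H$ with components $u_n\in V_n$, where $n$ is again a running index, define
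\[ \|u\|_s^2=\sum_{n\geq1}n^{2s}\|u_n\|^2, \]
and let $\langle\cdot,\cdot\rangle_s$ be the associated inner product. We write $\lesssim$ for an inequality up to a constant which depends only on $s$ and on the top.

We need two inequalities for a polynomial $f$ of degree at most $n$, $n\geq1$:
\begin{equation}\label{markov}
\|f\|_{C^k}\leq{\rm const}(k)\,n^{2k+3}\|f\|,\qquad
\|u\cdot\nabla f\|\lesssim n\,\|u\|_{C^1}\|f\|\quad\mbox{if $u$ is tangent to }\partial D .
\end{equation}
To prove them we may take $D$ to be the unit ball, by a linear change of variables. Markov's inequality $\|\nabla f\|_\infty\leq n^2\|f\|_\infty$ \cite{Klg} shows that $|f|\geq\frac12\|f\|_\infty$ on a set of measure $\gtrsim n^{-6}$, and the first inequality follows. For the second, let $\mathbf{a}={\rm Id}-x\otimes x$. The operator $-\nabla\cdot\mathbf{a}\nabla$ is symmetric on polynomials, and multiplies a homogeneous polynomial of degree $l$ by $l(l+3)$, up to terms of lower degree. Hence $\int\nabla f\cdot\mathbf{a}\nabla f\leq n(n+3)\|f\|^2$. For tangent $u$ we have
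\[ u\cdot\mathbf{a}^{-1}u=|u|^2+\frac{(x\cdot u)^2}{1-|x|^2}\lesssim\|u\|_{C^1}^2, \]
and the Cauchy--Schwarz inequality concludes. In particular, the norms $\|\cdot\|_s$ together control all $C^k$ norms.

\begin{lem}\label{tame}
Let $u,f\in H$ be real, with all their norms $\|\cdot\|_s$ finite. For $s\geq8$,
\begin{gather*}
|\langle\bP(u\cdot\nabla f),f\rangle_s|\lesssim\big(\|u\|_8\|f\|_s+\|u\|_s\|f\|_8\big)\|f\|_s,\\
\|\bP(u\cdot\nabla f)\|_s\lesssim\|u\|_s\|f\|_{s+7}.
\end{gather*}
\end{lem}

\textit{Proof.} For $\varphi\in H$ consider
\[ t_{lnn'}=\int_D(u_l\cdot\nabla f_n)\cdot\varphi_{n'}=-\int_D(u_l\cdot\nabla\varphi_{n'})\cdot f_n . \]
Each of the three factors is orthogonal to all polynomials of lower degree. So $t_{lnn'}=0$ unless each index is smaller than the sum of the other two. By (\ref{markov}),
\begin{equation}\label{tbound}
|t_{lnn'}|\lesssim\min(l^5n,\,n^5)\,\|u_l\|\,\|f_n\|\,\|\varphi_{n'}\| .
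\end{equation}
For $\varphi=f$, antisymmetry gives
\[ \langle\bP(u\cdot\nabla f),f\rangle_s=\sum_l\sum_{n<n'}\big((n')^{2s}-n^{2s}\big)\,t_{lnn'} . \]
If $l\leq n$, the weight is $\lesssim l\,n^{s-1}(n')^s$, and $|n-n'|<l$. By the first bound in (\ref{tbound}) and the Cauchy--Schwarz inequality, these terms contribute
\[ \lesssim\sum_ll^7\|u_l\|\,\|f\|_s^2\lesssim\|u\|_8\|f\|_s^2 . \]
If $l>n$, the weight is $\lesssim l^s(n')^s$, and $|l-n'|<n$. By the second bound, these terms contribute
\[ \lesssim\sum_nn^6\|f_n\|\,\|u\|_s\|f\|_s\lesssim\|f\|_8\|u\|_s\|f\|_s . \]
This is the first estimate. For general $\varphi$, we use $n'\leq2ln$ and $|l-n'|<n$ to obtain
\[ |\langle\bP(u\cdot\nabla f),\varphi\rangle_s|\lesssim\sum_nn^{s+6}\|f_n\|\,\|u\|_s\|\varphi\|_s, \]
which gives the second. $\ \blacksquare$
\medskip

By Lemma \ref{nut}(ii), there is a Euclidean norm $|\cdot|$ on $\cB$ for which $L$ is skew-symmetric. For $U=b+u$, with $b\in\cB$ and $u\in\bigoplus_{n\geq2}V_n$, set $\|U\|_s^2=|b|^2+\|u\|_s^2$. Then $L$ is bounded, and for $s\geq8$:
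\begin{subequations}\label{est}
\begin{gather}
\langle LW,W\rangle_s=0,\qquad\|Q(W,U)\|_s\lesssim\|W\|_s\|U\|_{s+7},\\
|\langle Q(U,W),W\rangle_s|\lesssim\big(\|U\|_8\|W\|_s+\|U\|_s\|W\|_8\big)\|W\|_s .
\end{gather}
\end{subequations}
Indeed, the component of $Q(U,W)$ in $\cB$ is $\lesssim\|U\|_0\|W\|_0$, as one sees by integrating the transport term by parts against fields of $V_1$. In (\ref{Qform}), the Coriolis term and the transport of the $V_1$ part of $v'$ are multiplications by constant matrices, which after projection preserve each $V_n$. The rest is covered by Lemma \ref{tame}.
\medskip

\textit{Proof of Theorem \ref{main}.} The set $\cN_c$ is countable, and it is dense by Proposition \ref{dense}. Linear stability follows from Lemma \ref{nut}(ii).

We first sum the series (\ref{series}) in the sense of Borel. Let $\chi$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For $\tau\geq1$ set
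\[ U^a(t)=\tau^{-1}Y_1(\boldsymbol\lambda t)+\sum_{j\geq2}\chi(\tau/\tau_j)\,\tau^{-j}Y_j(\log\tau,\boldsymbol\lambda t). \]
We choose $\tau_j\geq j$ so large that the $j$-th term and its time derivative are bounded by $2^{-j}\tau^{1-j}$ in the norm $\|\cdot\|_j$. Then $U^a$ differs from the $N$-th partial sum of (\ref{series}) by $O(\tau^{-N})$ in every norm, and so does its time derivative. By (\ref{rec}) and (\ref{est}), the residual $\mathbf{r}=\dot U^a-LU^a-Q(U^a,U^a)$ and $U^a$ satisfy, for all $s$ and $N$,
\begin{equation}\label{res}
\|\mathbf{r}\|_s=O(\tau^{-N}),\qquad\|U^a-\tau^{-1}Y_1\|_s=O(\tau^{-3/2}).
\end{equation}

Let $P_n$ be the projection onto $\cB\oplus V_2\oplus\dots\oplus V_n$; it is orthogonal for every $\langle\cdot,\cdot\rangle_s$. Let $W=W_n$ solve, forward in time, the ordinary differential equation
\begin{equation}\label{gal}
\dot W=LW+P_n\big(Q(U^a+W,W)+Q(W,U^a)-\mathbf{r}\big),\qquad W(-n)=0 .
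\end{equation}
By (\ref{est}), for $s\geq8$,
\begin{equation}\label{gron}
\frac d{dt}\|W\|_s\leq\Lambda_s\big(\tau^{-1}+\|W\|_8\big)\|W\|_s+\|\mathbf{r}\|_s,
\end{equation}
with $\Lambda_s$ independent of $n$. As long as $\|W\|_8\leq1/\tau$, Gronwall's lemma and (\ref{res}) give
\begin{equation}\label{small}
\|W(-\tau)\|_s\leq\int_\tau^\infty\Big(\frac{\tau'}\tau\Big)^{2\Lambda_s}\|\mathbf{r}(-\tau')\|_s\,d\tau'=O(\tau^{-N})
\end{equation}
for all $s\geq8$ and all $N$. Choose $\tau_0\geq1$ such that, for $s=8$ and $\tau\geq\tau_0$, this integral is at most $1/(2\tau)$. By continuity, $W_n$ exists on $[-n,-\tau_0]$ for each $n>\tau_0$, and satisfies (\ref{small}) there for every $s\geq8$.

By (\ref{gal}), the derivatives $\dot W_n$ are also bounded in every norm, uniformly in $n$. Bounded sets for $\|\cdot\|_{s+1}$ are precompact for $\|\cdot\|_s$. By Ascoli's theorem a subsequence converges in every norm, locally uniformly on $(-\infty,-\tau_0]$, to a limit $W$ satisfying (\ref{small}). The sum $U=U^a+W$ solves (\ref{LQ}). It is smooth in $x$ by (\ref{markov}), and in $t$ by the equation. Since $|\gamma|$ is conserved and tends to $1$, it equals $1$. Finally $U=\tau^{-1}Y_1+O(\tau^{-3/2})$ in every $C^k$ norm. Only $\Phi_3$ contributes to the components $\gamma_\perp$ and $\omega_\perp$ of $Y_1$, so (\ref{Phi3}) gives (\ref{asym}). Both components are nonzero at any sufficiently negative time $t_0$. $\ \blacksquare$

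\begin{rem}
A perturbation of size $\epsilon$ taken on this orbit reaches a fixed size in a time of order $1/\epsilon$. This order cannot be improved, since (\ref{est}) gives $\frac d{dt}\|U\|_8\lesssim\|U\|_8^2$.
\end{rem}

\textit{Proof of Corollary \ref{resid}.} Let $O_k$ be the interior of the set of $g>C-A$ for which a solution with the stated property exists for this $k$. Every unstable $g$ has the property, because $\phi(\epsilon)\to0$. So $O_k$ contains the open set where $G=g$ has a nonreal root.

Let $g_0$ be as in Theorem \ref{main}, and let $U^0$ be a piece of the corresponding orbit, on a bounded time interval, which has the property. The parameter $g$ enters (\ref{LQ}) only through the restriction of $L$ to $\cB$. For $g$ near $g_0$ we solve (\ref{gal}) on that interval, with $U^a=U^0$, with $W=0$ initially, and with the norms defined at $g_0$. The residual is $O(|g-g_0|)$, and (\ref{gron}) holds with a constant in place of $\tau^{-1}$. We obtain a smooth solution with the same initial value as $U^0$, which stays within $O(|g-g_0|)$ of it. Hence $g_0\in O_k$. By the proof of Corollary \ref{sharp}, $O_k$ is dense, and Baire's theorem applies to $\bigcap_kO_k$. $\ \blacksquare$

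%-------------------------------------------------
\renewcommand{\theequation}{A-\arabic{equation}}
\setcounter{equation}{0}
\section*{\small APPENDIX}
%-------------------------------------------------

We keep the notation of (\ref{disp}). Write $d=2N+\varepsilon$ with $\varepsilon\in\{0,1\}$, and let $y_1,\dots,y_N$ be the squares of the positive zeros $z_j$. Let $(r,\vartheta,x_3)$ be cylindrical coordinates. For $0<|\mu|<1$ put
\begin{equation}\label{zeta}
\zeta=\frac{c^2\mu^2}{1-\mu^2},\qquad y=\frac\zeta{1+\zeta},\qquad
\Psi(\zeta)=\frac\varepsilon\zeta+\sum_{j=1}^N\frac2{(1-y_j)\zeta-y_j}.
\end{equation}
Substitution gives $\Psi(\zeta)=\frac{1-\mu^2}\mu\sum_{j=1}^d\frac{b_j}{\mu-\mu_j}$. Hence $F(\mu)=0$ is equivalent to
\begin{equation}\label{disp2}
\Psi(\zeta)=|m|-\frac m\mu .
\end{equation}

\textit{Proof of Lemma \ref{bryan}.} Let $\mu\neq0$ be a zero of $F$. Given a polynomial $p$ proportional to $e^{im\vartheta}$, the equation $-2i\mu u+2e_3\times u=-\nabla p$ determines a polynomial field $u$, with
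\[ u_r=\frac{i(\mu\,\partial_rp-mp/r)}{2(1-\mu^2)},\qquad u_3=-\frac{i\,\partial_3p}{2\mu}. \]
This field is solenoidal and tangent to $\partial D$ if
\begin{equation}\label{poinc}
(\partial_1^2+\partial_2^2)p=\frac{c^2}\zeta\,\partial_3^2p,\qquad
\Big(r\partial_r-\frac1\zeta x_3\partial_3\Big)p=\frac m\mu\,p\quad\mbox{on }\partial D .
\end{equation}
We take
\[ p=r^{|m|}e^{im\vartheta}x_3^\varepsilon\prod_{j=1}^Nq_j,\qquad
q_j=\frac{(1-y)r^2}{1-y_j}+\frac{y\,x_3^2}{c^2y_j}-1 . \]
In Bryan's coordinates $X,X'$, defined by $(1-y)r^2=(1-X^2)(1-X'^2)$ and $\sqrt y\,x_3/c=XX'$, one has
\[ y_j(1-y_j)\,q_j=(X^2-y_j)(X'^2-y_j). \]
So $p$ is a multiple of $P_\ell^{|m|}(X)P_\ell^{|m|}(X')e^{im\vartheta}$. This is a solid spheroidal harmonic with $r^2$ replaced by $-(1-y)r^2$ and $x_3$ by $\sqrt y\,x_3/c$, and it therefore solves the first equation (\ref{poinc}). On $\partial D$ a direct computation gives
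\[ q_j=\frac{(y-y_j)(x_3^2/c^2-y_j)}{y_j(1-y_j)},\qquad
\Big(r\partial_r-\frac1\zeta x_3\partial_3\Big)q_j=-\frac{2q_j}{(1-y_j)\zeta-y_j}, \]
so the second equation (\ref{poinc}) reduces to (\ref{disp2}).

We have obtained a solution $u$ of (\ref{wave}) of degree exactly $n$. The value $\mu=0$ is a zero of $F$ only for $m=0$ and $n$ odd, and then we take $u=r^{n-1}e_3\times x$. In all cases the component of $u$ in $V_n$ is nonzero. By Proposition \ref{poly}, it is an inertial wave with the same frequency and azimuthal number. The pairs $(m,\mu)$ are distinct, so these waves are orthogonal. Their number is
\[ (\ell-1)+2\sum_{m=1}^{\ell-1}(\ell-m)=\ell^2-1=\dim V_n.\qquad\blacksquare \]

\textit{Proof of Lemma \ref{branches}.} (i) As $c\to0$, we have $\mu_j\to\sgn z_j$ and $b_j\to z_j^{-2}$ for $z_j\neq0$. A zero of $F$ between two poles of the same sign thus tends to $\pm1$. If $d$ is odd, $0$ is a pole with residue $c^{-2}$, and $\mu F(\mu)=c^{-2}+O(1)$ on compact subsets of $(-1,1)$. So the zeros next to this pole also tend to $\pm1$. None of these zeros changes sign as $c$ varies. There remains the central zero, for $d$ even. In that case $F$ converges, locally uniformly on $(-1,1)$, to
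\[ \frac{|m|}{\mu+\sgn m}+\frac S2\Big(\frac1{\mu-1}+\frac1{\mu+1}\Big),\qquad S=\sum_{j=1}^dz_j^{-2}. \]
This function changes sign at $m/(|m|+S)$, which is therefore the limit of the central zero.

(ii) For $d$ even, $P_\ell^{|m|}(z)$ is an even function, proportional to $(1-z^2)^{|m|/2}\prod(z-z_j)$. The second derivative of its logarithm at $z=0$ is $-|m|-S$. By Legendre's equation it also equals $m^2-\ell(\ell+1)$. Hence $S=d(\ell+|m|+1)$ and $\min z_j^2\leq1/\ell$. It remains to use $\sqrt{b_j}\leq1/\min(1,c)$.

(iii) By (\ref{zeta}), the function $\zeta(c)$ belongs to $\bR(c^2,\mu)$. Conversely, for $m\neq0$, Eqs. (\ref{zeta}) and (\ref{disp2}) give
\[ \mu=\frac m{|m|-\Psi(\zeta)},\qquad c^2=\frac{\zeta\,\Psi(\zeta)\big(\Psi(\zeta)-2|m|\big)}{m^2}. \]
So $\zeta$ is not constant and $\bR(c^2,\mu)=\bR(\zeta)$. The degree of this field over $\bR(c^2)$ is the degree of the last rational function of $\zeta$. That function has $N$ double poles $y_j/(1-y_j)$, a simple pole at $0$ if $\varepsilon=1$, and no other pole, infinity included. Its degree is $2N+\varepsilon=d$.

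(iv) The $z_j$ are algebraic numbers, so every frequency is algebraic over $\mathbf{Q}(c)$, and so is any integer combination $f$ of frequencies. If the analytic function $f$ is not identically zero, it satisfies an equation $\sum_jp_j(c)f^j=0$ with $p_j\in\mathbf{Q}[c]$ and $p_0\neq0$. Every zero of $f$ is then a zero of $p_0$, hence an algebraic number. $\ \blacksquare$

\end{document}
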